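\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\begin{document}

\title{Stochastic Block Models with Many Classes: Anderson Transition, Local Law and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bulk phase diagram of a sparse Stochastic Block Model with $k$ classes of size $N$, degree $d$ inside a class, and $m$ edges leaving each class, where $k,d,m$ are powers of $N$. If $m\gg\max(\sqrt d,d/k)$, the local semicircle law holds on the optimal scale, the local statistics are those of the GOE, and every bulk eigenvector occupies $\min(k,km/d)$ classes, up to a factor $N^{o(1)}$. If $m\ll\max(\sqrt d,d/k)$, almost all bulk eigenvectors live on one class, and the local statistics are Poisson when $k$ grows polynomially. For $k\gg\sqrt d$ the fractal dimension of the eigenvectors jumps at the transition.
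\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Stochastic Block Model}
In a Stochastic Block Model (SBM), edges appear independently, with probabilities that depend on the classes of their endpoints. Spectral clustering uses the outlying eigenvalues of such a graph. This paper concerns the bulk of the spectrum: how many edges must run between the classes before the graph behaves like a single random matrix?

Let $[n]=V_1\cup\dots\cup V_k$ with $k\ge2$ and $|V_a|=N$. Join two distinct vertices with probability $p$ if they are in the same class and with probability $q$ otherwise, and let $A$ be the adjacency matrix. Put $d=Np$ and $m=Nnq$. The expected number of edges leaving a class lies between $m/2$ and $m$. We assume
\begin{equation}\label{par}
d=N^{\delta+o(1)},\quad k=N^{\kappa+o(1)},\quad m=N^{\mu+o(1)},\qquad 0<\delta<1,\quad \kappa\ge0,\quad 0<\mu<1+\delta .
\end{equation}
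The upper bound on $\mu$ says that most neighbors of a vertex are in its own class. We write $\ll$ for a strict inequality between exponents. Three energy scales matter:
\[
\Delta=\frac{\sqrt d}{N},\qquad \zeta=\frac{\sqrt d}{n},\qquad \Gamma=\frac q\zeta=\frac md\,\Delta .
\]
The first two are the eigenvalue spacings of one class and of the whole graph. The third is the width that Fermi's golden rule assigns to an eigenvalue of one class once the classes are joined.

\subsection{Local laws, universality and localization in related models}
Dumitriu and Zhu \cite{DZ} proved a local law and an eigenvector bound for sparse Wigner-type matrices, and applied them to SBMs with an unbounded number of classes. They left universality open, and they assumed that all edge probabilities are comparable. Comparable variances are also assumed in the universality results \cite{AEK,AC}. For one Erd\H os--R\'enyi graph, delocalization and GOE statistics are now known at much lower degrees \cite{EKYY,HLY,HKM,HK,Div}. Localized eigenvectors of that graph \cite{ADK} come from atypical degrees, and disappear when $d\gg\log N$.

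The closest work on weakly coupled classes is by Stone, Yang and Yin \cite{SYY}. They couple a \emph{fixed} number of Wigner blocks and find a single transition, which corresponds to $m\approx d$ here. They single out a polynomially growing number of blocks as the more relevant case. For blocks on a lattice, see \cite{PSSS} for localization with Gaussian blocks and \cite{TYY} for lower bounds on the localization length.

A fractal phase was predicted for the Rosenzweig--Porter model in \cite{KKCA} and proved in \cite{vSW,Ben,CEH}. There the coupling is a dense Wigner matrix. Heavy-tailed and sparse couplings have been studied in physics \cite{BT,KV}. The resonance mechanism behind our threshold $\sqrt d$ is familiar from the Anderson model on trees \cite{AW}.

\subsection{This paper}
Our main results, Theorems \ref{deloc} and \ref{loc}, give the following phase diagram, with $m_c=\max(\sqrt d,d/k)$.
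\begin{center}
\begin{tabular}{lll}
regime & classes occupied by a bulk eigenvector & local statistics\\ \hline
$m\gg d$ & $k$ & GOE\\
$m_c\ll m\le dN^{o(1)}$ & $km/d$ & GOE\\
$m\ll m_c$ & $1$ (almost all eigenvectors) & Poisson (if $\kappa>0$)
\end{tabular}
\end{center}
Since $m/d=nq/p$, complete delocalization needs only $q/p\gg1/n$, and this is sharp. Universality survives further, down to $m_c$. When $k\gg\sqrt d$, the number of occupied classes jumps from $1$ to $k/\sqrt d$ at $m\approx\sqrt d$. To our knowledge this is the first proof of an Anderson transition in the bulk of an SBM. The graph is unweighted and its degrees are all $(1+o(1))d$. We do not treat the critical exponent $m=m_cN^{o(1)}$, subpolynomial $d$, or the spectral edges.

There are two main tools. The first is a local law for an arbitrary matrix plus a random graph, which may have far fewer edges than vertices. It uses random characteristics as in \cite{vSW} and the Bernoulli flow of Henheik and Knowles \cite{HK}. Its form, with errors relative to the imaginary part of the resolvent, parallels \cite{CEH}.

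The second is a Wegner estimate for $G(N,p)$ on all polynomially small scales, uniform in a boundary condition. Such estimates were known for smooth entries \cite{ESY} and for dense discrete matrices \cite{CJMS}. Our proof adapts the decoupling and lattice arguments of \cite{RV,Ver}. We then derive localization and Poisson statistics along the lines of \cite{AM,SW,Min,CGK}, and GOE statistics by comparison with Dyson Brownian motion \cite{LSY}.

\section{Deformed Sparse Matrices}\label{gen}

Throughout, $N\to\infty$, $d=Np=N^{\delta+o(1)}$, and $\eps>0$ is fixed and small in terms of the other fixed parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-N^{-\nu}$ for every fixed $\nu$ and large $N$. We write $z=E+i\eta\in\mathbb H$, $G_{uv}=u^TGv$, $J=\one\one^T$, and
\[
\cB_\theta=\{|E|\le(2-\theta)\sqrt d\},\qquad \varrho(z)=\im m_{\rm sc}(z/\sqrt d),\qquad \Xi_E(X)=\sum_j\delta_{(\lambda_j(X)-E)/\zeta}.
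\]
Here $\theta>0$ is fixed, and $m_{\rm sc}$ is the Stieltjes transform of the semicircle density $\rho_{\rm sc}$. Let $\mathsf G$ be a GOE matrix with off-diagonal variance $1$.

The resolvent of a real symmetric matrix $X$ satisfies Ward's identity $\|G(z)u\|^2=\im G_{uu}/\eta$ for real $u$, and
\begin{gather}
\|G(z)u\|\le\Big(1+\frac{|z-z'|}{\dist(z,\spec X)}\Big)\|G(z')u\|,\quad
|G_{uv}(z)-G_{uv}(z')|\le|z-z'|\,\|G(z)u\|\,\|G(z')v\|,\label{res}\\
\sum_{|\lambda_j-E|\le\eta}u_j(x)^2\le2\eta\im G_{xx}(z),\label{mass}
\end{gather}
where $u_j$ are orthonormal eigenvectors. The adjacency matrix $B$ of $G(N,p)$ satisfies $\|B-pJ\|\le C\sqrt d$ w.o.p. \cite{BvH}.

Let $H$ be a deterministic real symmetric $n\times n$ matrix, $N\le n\le N^{C_0}$, and put $M(w)=(H-w)^{-1}$. Let $\cE$ be a set of pairs of distinct indices, with independent rate one exponential clocks $T_{xy}$. For $q\le1/2$ set $T=-\log(1-q)$, $c_t=(1-q)e^t$, $S_{xy}=e_xe_y^T+e_ye_x^T$, and
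\[
X_t=H+\sum_{\{x,y\}\in\cE}\big(1-q-c_t1_{\{T_{xy}>t\}}\big)S_{xy},\qquad 0\le t\le T.
\]
Then $X_0=H$, and $X_T-H$ has independent centered Bernoulli$(q)$ entries on $\cE$. The entries in $\cE_t=\{T_{xy}>t\}$ jump by $c_t\in[1/2,1]$ at rate one and have drift $-c_t$.

\begin{theorem}[Local law for an arbitrary deformation]\label{flow}
Fix $\sigma,C_0>0$. Let $\cV\supset\{e_1,\dots,e_n\}$ consist of at most $N^{C_0}$ nonzero real vectors, and let $\cD\subset\{w\in\mathbb H:|w|\le N^{C_0}\}$, both deterministic. Suppose each index lies in at most $D$ pairs outside $\cE$, where $D\ge\max(nq,N^\sigma)$. Suppose that for some $\Lambda\le N^{-\sigma}$ and all $w\in\cD$, $u\in\cV$, $x\in[n]$,
\begin{equation}\label{hyp}
|M_{ux}(w)|^2\le\Lambda\im M_{uu}(w),\qquad D\Lambda q\le N^{-\sigma}\im w .
\end{equation}
Let $t\le T$, $G(z)=(X_t-z)^{-1}$ and $\hat q=\int_0^tc_s^2ds$. There is a random continuous map $z\mapsto w(z)$ on $\mathbb H$, with $\im w\ge\eta$ and $|w-z|\le2nq/\eta$, such that w.o.p. the following holds. Whenever $w=w(z)\in\cD$ and $\eta\ge\max(N^{-C_0},N^\sigma q/\im w)$, we have for all $u,v\in\cV$
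\begin{gather*}
|G_{uv}(z)-M_{uv}(w)|\le N^{-\sigma/5}\sqrt{\im M_{uu}(w)\im M_{vv}(w)},\\
|w-z-\hat q\tr M(w)|\le N^{-\sigma/5}q\im\tr M(w).
\end{gather*}
In particular $|G_{ux}|^2\le C\Lambda\im G_{uu}$. The same holds for $H+\sqrt q\,\mathsf G$ in place of $X_t$, with $\hat q=q$ and no conditions involving $D$.
\end{theorem}

\begin{theorem}[Criterion for universality]\label{univ}
Fix $\sigma>0$. Suppose $\|H\|\le N^{C_0}$, $N^\sigma\zeta^2\le q\le2d/n$, and each index lies in at most $2d$ pairs outside $\cE$. Let $\Lambda(1+d\zeta)\le N^{-\sigma}$. Suppose that for all fixed $\eps,\theta$ and each $t\in[(1-N^{-\sigma/2})T,T]$, w.o.p. the resolvent of $X_t$ satisfies
\begin{equation}\label{U}
\zeta\im\tr G(z)=\varrho(z)+o(1),\qquad|G_{xy}(z)|^2\le\Lambda\im G_{xx}(z)\qquad(E\in\cB_\theta,\ N^\eps\zeta\le\eta\le\sqrt d/2).
\end{equation}
Then for fixed $E_0\in(-2,2)$, $\Xi_{E_0\sqrt d}(X_T)$ converges in law to the $\mathrm{Sine}_1$ process of intensity $\rho_{\rm sc}(E_0)$. Moreover, for fixed $\theta$ and fixed $\phi\in C_c^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$, there is $c_0>0$ such that
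\begin{equation}\label{bump}
\E\int N^{c_0}\phi(N^{c_0}x)\,\Xi_E(X_T)(dx)=\rho_{\rm sc}(E/\sqrt d)+o(1)\quad\text{uniformly in }E\in\cB_\theta .
\end{equation}
\end{theorem}

\begin{theorem}[Wegner estimate]\label{weg}
Let $B$ be the adjacency matrix of $G(N,p)$. Let $\Sigma$ be a deterministic complex symmetric matrix supported on $P\times P$, with $|P|\le\sqrt d$ and $\im\Sigma\le0$. Put $G(z)=(B+\Sigma-z)^{-1}$. For fixed $\eps,\theta,C_0$, the following hold uniformly in $\Sigma$, $E\in\cB_\theta$ and $N^{-C_0}\le\eta\le2\sqrt d$.
\begin{enumerate}
\item[(a)] $\E|G_{xy}|\le N^\eps d^{-1/2}$ and $\E\|Ge_x\|\le N^\eps\sqrt{N/d}$ for all $x,y$.
\item[(b)] If $\Sigma$ is real and $\|\Sigma\|\le N^{C_0}$, then $\Delta\,\E\im\tr G=\varrho(z)+o(1)$.
\item[(c)] If $\Sigma$ is real and $\eta\le\Delta$, the number $\mathcal N$ of eigenvalues in $[E-\eta,E+\eta]$ satisfies $\E[\mathcal N;\mathcal N\ge2]\le N^\eps(\eta/\Delta)^2$.
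\end{enumerate}
\end{theorem}

\subsection{Proof of Main Results}

\subsubsection{Proof of Theorem \ref{flow}}
A characteristic is a solution of $\dot z_s=-c_s^2\tr(X_s-z_s)^{-1}$. Solve this backwards from $z_t=z$ and put $w(z)=z_0$. The imaginary part increases backwards in time, so $w(z)$ is defined, continuous, and satisfies the two a priori bounds.

\emph{One characteristic.} Start at a deterministic $w\in\cD$. Write $\eta_s=\im z_s$, $G=(X_s-z_s)^{-1}$, $I_u=\im M_{uu}(w)$ and $\vartheta=\sum_xI_x$. By \eqref{hyp}, $I_x\le\Lambda$. Stop at time $s_*\le t$ as soon as one of the following occurs:
\begin{enumerate}
\item[(i)] $\eta_s\le\frac12\max(N^{-C_0},N^\sigma q/\im w)$;
\item[(ii)] some index lies in more than $4D$ pairs outside $\cE_s$;
\item[(iii)] $|G_{uv}-M_{uv}(w)|>N^{-\sigma/4}\sqrt{I_uI_v}$ for some $u,v\in\cV$.
\end{enumerate}
By Chernoff's bound, w.o.p. (ii) never occurs. Before $s_*$,
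\[
|G_{ux}|^2\le C\Lambda I_u,\quad|G_{xy}|\le C\Lambda,\quad\|Gu\|^2\le CI_u/\eta_s,\quad\sum_y|G_{yy}|^2\le C\Lambda\vartheta,\quad-\dot\eta_s\asymp\vartheta .
\]
The last relation gives $\eta_s\ge c(\eta_{s_*}+\eta_0(s_*-s)/s_*)$. Hence
\begin{equation}\label{ints}
\int_0^{s_*}\frac{ds}{\eta_s^2}\le CN^{-\sigma},\qquad\int_0^{s_*}\frac{ds}{\eta_s}\le\frac{Cq\log N}{\im w},\qquad\int_0^{s_*}\frac{\vartheta\,ds}{\eta_s}\le C\log N .
\end{equation}

Adding $hS_{xy}$ to the matrix changes $G_{uv}$ by
\begin{equation}\label{jump}
\frac{G_{ux}G_{xv}G_{yy}+G_{uy}G_{yv}G_{xx}-\beta(G_{ux}G_{yv}+G_{uy}G_{xv})}{Q},\qquad\beta=\frac1h+G_{xy},\quad Q=\beta^2-G_{xx}G_{yy}.
\end{equation}
With $h=c_s$, the drift of $G_{uv}$ is therefore
\[
\sum_{(x,y):\{x,y\}\in\cE_s}\Big[G_{ux}G_{xv}\frac{G_{yy}}Q+G_{ux}G_{yv}\Big(h-\frac\beta Q\Big)\Big]-h^2(G^2)_{uv}\tr G,
\]
where
\[
\frac{G_{yy}}Q=h^2G_{yy}+O(|G_{xy}|^2+|G_{yy}|^2),\qquad h-\frac\beta Q=h^2G_{xy}+O(|G_{xy}|^2+|G_{xx}G_{yy}|).
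\]
Summed over all $(x,y)$, the leading terms give $h^2(G^2)_{uv}\tr G+h^2(G^3)_{uv}$. The first of these cancels, and the second is at most $\|Gu\|\|Gv\|/\eta_s$. By Schur's test and Cauchy--Schwarz, the missing pairs contribute $O(D\Lambda)\|Gu\|\|Gv\|$ and the remainders contribute $O(\Lambda/\eta_s+\Lambda\vartheta)\|Gu\|\|Gv\|$. By \eqref{hyp} and \eqref{ints}, the integrated drift is $O(N^{-\sigma}\log N)\sqrt{I_uI_v}$.

The jumps are $O(\Lambda)\sqrt{I_uI_v}$. The predictable quadratic variation grows at rate at most
\[
C\|Gu\|^2\|Gv\|^2+C\sum_x|G_{ux}G_{xv}|^2\sum_y|G_{yy}|^2\le CI_uI_v\big(\eta_s^{-2}+\Lambda^2\vartheta/\eta_s\big),
\]
so its total is $O(N^{-\sigma})I_uI_v$. By Freedman's inequality, the stopped martingale part is at most $N^{-\sigma/3}\sqrt{I_uI_v}$ w.o.p. Thus w.o.p. (iii) does not occur.

\emph{All characteristics.} Apply this to an $N^{-C}$-net of $\cD$, with $C$ large. For two characteristics, \eqref{res} and Ward's identity give
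\[
|\tr G(z_s)-\tr G(z_s')|\le\frac{|z_s-z_s'|}2\Big(\frac{\im\tr G(z_s)}{\eta_s}+\frac{\im\tr G(z'_s)}{\eta'_s}\Big).
\]
Therefore $|z_s-z_s'|\sqrt{\eta_s\eta_s'}$ is nonincreasing. If $z$ is as in the theorem, the characteristic from the net point nearest to $w(z)$ stays polynomially close to the one ending at $z$, and so it is not stopped by (i). By \eqref{res} its estimates transfer to $z$. The second claim follows from $w-z=\int_0^tc_s^2\tr G\,ds$.

In the Gaussian case, let $X_s-H$ be a symmetric Brownian motion, $c_s=1$ and $t=q$. It\^o's formula produces exactly the two leading drift terms, and quadratic variation at rate $O(\|Gu\|^2\|Gv\|^2)$. The proof is otherwise the same. \qed

\subsubsection{Proof of Theorem \ref{univ}}
Let $t_0=T-N^{2\eps}\zeta^2$. For $t_0\le t\le T$ put $v_t=\int_t^Tc_s^2ds$ and $\tilde X_t=X_t+\sqrt{v_t}\,\mathsf G$. Let $z_1=E+iN^{3\eps}\zeta$, and apply the Gaussian case of Theorem \ref{flow} with $H=X_t$. The a priori bounds place $w(z_1)$ in the domain of \eqref{U}, with $\theta/2$ for $\theta$. So w.o.p. the resolvent of $\tilde X_t$ satisfies, with $I_x=\im G_{xx}(z_1)$,
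\[
|G_{xy}(z_1)|^2\le C\Lambda I_x,\qquad\sum_xI_x\le C/\zeta .
\]
By \eqref{jump}, the entries with indices in $\{x,y\}$ obey the same bounds after $hS_{xy}$ is added, for any $|h|\le1$. Let $z=E+\zeta\omega$ with $|\omega|\le C$, and put $\chi=N^{3\eps}/|\im\omega|$. For $a,b\in\{x,y\}$, \eqref{res} gives
\[
|G_{ab}(z)|\le C\chi\sqrt{\Lambda\min(I_a,I_b)},\qquad\zeta|(G^2)_{ab}(z)|\le C\chi^2\sqrt{I_aI_b}.
\]
The $j$th derivative of $\zeta\tr G(z)$ in $h$ is $\pm j!\,\zeta\tr[S_{xy}G^2(S_{xy}G)^{j-1}]$. For $j=1,2,3$ it is bounded by $C\chi^4$ times, respectively,
\[
\sqrt{I_xI_y},\qquad\sqrt{\Lambda I_xI_y}\,(\sqrt{I_x}+\sqrt{I_y}),\qquad\Lambda I_xI_y .
\]

Let $\varphi\ge0$ be smooth and supported in a fixed interval, and let $F(X)$ be either $\int\varphi\,d\Xi_E(X)$ or $\exp(-\int\varphi\,d\Xi_E(X))$. The Helffer--Sj\"ostrand formula with a fifth order extension absorbs the powers of $\im\omega$. Writing $K=N^{C\eps}(1+\|\varphi\|_{C^6})^3$, we obtain w.o.p.
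\[
|\partial_h^2F|\le K\Lambda(I_x+I_y),\qquad|\partial_h^3F|\le K\Lambda I_xI_y .
\]
These derivatives are always polynomially bounded. In $\frac d{dt}\E F(\tilde X_t)$, the first order terms cancel against the drift of $X_t$. On $\cE_t$ the second order terms cancel against the Gaussian part. What remains is the third order term on $\cE_t$, and the second order term on the other $O(d)$ entries of each row. Consequently
\begin{equation}\label{comp}
|\E F(X_T)-\E F(\tilde X_{t_0})|\le CN^{2\eps}\zeta^2K\Lambda(\zeta^{-2}+d/\zeta)\le N^{-\sigma/2}(1+\|\varphi\|_{C^6})^3 .
\end{equation}

We now use \cite[Theorem 2.2]{LSY}, in the following form. Let $V$ be deterministic with $\|V\|\le n^C$. Suppose its Stieltjes transform satisfies $c\le\im m_V(x+iy)\le C$ for $|x-E_0|\le n^{-1/4}$ and $g\le y\le10$, where $g\ge n^{-1+c}$. Let $n^cg\le s\le n^{-2/3}$, and let $\rho_s$ be the density at $E_0$ of the free convolution of the spectral measure of $V$ with a semicircle of variance $s$. Then there is $c'>0$ such that the local correlation functions of $V+\sqrt{s/n}\,\mathsf G$ at $E_0$, normalized by $\rho_s$, differ from those of the GOE by $O(n^{-c'})$ on each fixed $C_c^\infty$ test function.

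By \eqref{U}, this applies w.o.p. to $V=X_{t_0}/\sqrt d$, with $g=N^\eps/n$ and $s=nv_{t_0}/d$. The Stieltjes transform of the free convolution satisfies $m_s(z)=m_V(z+sm_s(z))$ and $|sm_s|\le\sqrt s$. As $\im z$ decreases to $0$, the imaginary part of $z+sm_s(z)$ cannot reach $g$, because there it would be at least $cs>g$. So \eqref{U} gives $\rho_s=\rho_{\rm sc}(E_0)+o(1)$. Together with \eqref{comp}, this proves the convergence to $\mathrm{Sine}_1$.

For the one-point function, the error in \cite{LSY} is a linear functional of the test function. By the uniform boundedness principle it is at most $Cn^{-c'}\|\varphi\|_{C^r}$ for some fixed $r$, for all $\varphi$ supported in a fixed interval. The GOE density converges uniformly in the bulk. This and \eqref{comp} give \eqref{bump} for small $c_0$. \qed

\subsubsection{Proof of Theorem \ref{weg}}
Put $\eta_1=N^\eps\Delta$. We need two lemmas, which are proved in Section \ref{aux}.

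\begin{lemma}\label{block}
Let $\Sigma$ be real symmetric and supported on $P\times P$ with $|P|\le\sqrt N$. Let $b\ne0$ be a deterministic real vector. Then w.o.p., for $E\in\cB_\theta$, $\eta_1\le\eta\le2\sqrt d$ and $u\in\{e_1,\dots,e_N,b\}$, the resolvent of $B+\Sigma$ satisfies
\[
\Delta\im\tr G=\varrho(z)+o(1),\qquad|G_{ux}|^2\le Cd^{-1/2}\im G_{uu}\le C'\|u\|^2/d .
\]
If $u$ vanishes on $P$ and $|\langle u,\one\rangle|\le p^{-1/2}\|u\|$, then also $\im G_{uu}\ge c\|u\|^2/\sqrt d$. Moreover $B+\Sigma$ is of the form $X_T$, and these bounds hold for $X_t$ whenever $t=(1-o(1))T$.
\end{lemma}

\begin{lemma}\label{lattice}
Fix $C_2$ and $\eps<\delta/10$. Let $|E|\le3\sqrt d$, let $Q\subset[N]$ be deterministic with $|Q|\le3N^{1-2\eps}$, and put $\Phi(v)=p\sum_{y\notin Q}\dist(v(y),\mathbb Z)^2$. Then w.o.p. $\Phi(v)\ge N^\eps$ for every $v\in\mathbb R^N$ such that
\[
(B-E)v=0\text{ off }Q,\qquad\|v\|_\infty\le C_2N^{(\eps-1)/2}\|v\|,\qquad N^\eps p^{-1/2}\le\|v\|\le N^{C_2}.
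\]
\end{lemma}

The function $\xi\mapsto(B+\re\Sigma+\xi\im\Sigma-z)^{-1}$ is bounded and holomorphic on $\mathbb H$. Its value at $i$ is thus an average of its values at real $\xi$, so we may assume that $\Sigma$ is real. By Lemma \ref{block} we may also assume $\eta\le\eta_1$. Write $z_1=E+i\eta_1$.

Fix $x\notin P$. Let $R(z)$ be the resolvent of the minor of $B+\Sigma$ without $x$, to which both lemmas apply, and let $a$ be the removed column. Then $f(z):=z+a^TR(z)a=-1/G_{xx}(z)$. For an event $\Omega$ determined by the minor,
\begin{equation}\label{four}
\E[1_\Omega G_{xx}(z)]=2\pi i\int_0^\infty\psi_\tau(z)\,d\tau,\qquad\psi_\tau(z)=\E[1_\Omega e^{2\pi i\tau f(z)}].
\end{equation}
We claim that $\tau>\tau_0:=N^{3\eps}/\sqrt d$ contributes $O(N^{-\nu})$ for every $\nu$. Since $|\psi_\tau|\le e^{-\tau\eta}$, we need only consider $\tau\le N^{C_0+1}$.

\emph{Real energies.} Let $E'\in\cB_{\theta/2}$ and $R=R(E')$. Fix a set $I_0$ of $\lfloor N^{1-2\eps}\rfloor$ indices of the minor outside $P$, and let $Q=P\cup I_0$. Let $b$ be the difference of two independent copies of the restriction of $a$ to $I_0$. Apply Cauchy--Schwarz in the coordinates of $a$ outside $I_0$, and use $|1-p+pe^{2\pi is}|\le e^{-cp\dist(s,\mathbb Z)^2}$. This gives
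\[
|\E_ae^{2\pi i\tau a^TRa}|^2\le\E_be^{-c\Phi(v)},\qquad v=2\tau Rb .
\]
W.o.p. $\|b\|^2\asymp dN^{-2\eps}$ and $|\langle b,\one\rangle|\le N^\eps\|b\|$. Let $R_1=R(E'+i\eta_1)$. By Lemma \ref{block} and the identity $R=R_1-i\eta_1R_1R$, w.o.p.
\[
\|Rb\|^2\ge\|R_1b\|^2\ge cN^{1-\eps}\|b\|^2/d,\qquad\|Rb\|_\infty\le C\|b\|d^{-1/2}+CN^{(\eps-1)/2}\|Rb\| .
\]
So if $\tau\ge\tau_0$ and $\|R\|\le N^{C_1}$, then $v$ satisfies the hypotheses of Lemma \ref{lattice}. Hence, for all fixed $C_1$ and $\nu$,
\[
|\psi_\tau(E')|\le\PP(\|R(E')\|>N^{C_1})+N^{-3\nu}.
\]

\emph{Complex energies.} Take $E'=E+\eta\xi$ with $\xi$ standard Cauchy. The average over $\xi$ of $\PP(\|R(E')\|>N^{C_1})$ is at most $N^{1-C_1}/\eta$. For large $C_1$ it follows that $|\psi_\tau(E')|\le N^{-2\nu}$ with $\xi$-probability at least $1/2$. The function $\log|\psi_\tau|$ is subharmonic and nonpositive, so $|\psi_\tau(z)|\le N^{-\nu}$. This proves the claim. In particular,
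\begin{equation}\label{cond}
|\E[1_\Omega G_{xx}(z)]|\le CN^{3\eps}d^{-1/2}\PP(\Omega)+N^{-\nu}.
\end{equation}

\emph{Parts (a) and (c).} By Lemma \ref{block} and \eqref{mass}, w.o.p. each eigenvector with eigenvalue within $\eta_1$ of $E$ has at least half its mass off $P$. Then $\mathcal N\le4\eta\sum_{x\notin P}\im G_{xx}(z)$, and \eqref{cond} gives $\E\mathcal N\le CN^{3\eps}\eta/\Delta$. If $\mathcal N\ge2$, then by interlacing each minor has an eigenvalue in $[E-\eta,E+\eta]$. Taking this event as $\Omega$ in \eqref{cond} gives (c), after renaming $\eps$.

The bound on $\E\mathcal N$, applied at all scales between $\eta$ and $\eta_1$, shows that $\Theta=1+\eta_1/\dist(z,\spec(B+\Sigma))$ has $\E\Theta\le N^{5\eps}$. By \eqref{res} and Lemma \ref{block} at $z_1$, w.o.p. $\|G(z)e_x\|\le C\Theta\sqrt{N/d}$ and $|G_{xy}(z)|\le C\Theta/\sqrt d$ for all $x,y$. This proves (a).

\emph{Part (b).} By Lemma \ref{block}, Theorem \ref{univ} applies with $n=N$, $q=p$ and $\Lambda=C/\sqrt d$. Convolving \eqref{bump} with the Poisson kernel proves (b) for $\eta\ge\eta':=N^{-c_0/2}\Delta$. Now let $\eta<\eta'$, $z'=E+i\eta'$, and take $\eps$ much smaller than $c_0$. By Lemma \ref{block}, w.o.p.
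\[
\|R(z_1)a\|^2\le\im f(z_1)/\eta_1\le CN.
\]
So \eqref{res} gives $|f(z)-f(z')|\le C\eta'N\Theta^2$, with $\Theta$ now defined for the minor. Take $\Omega$ to be the whole space. For $\tau\le\tau_0$ we get $|\psi_\tau(z)-\psi_\tau(z')|\le C(\tau_0\eta'N)^{1/2}N^{5\eps}$. By \eqref{four} and the claim,
\[
|\E G_{xx}(z)-\E G_{xx}(z')|\le N^{10\eps-c_0/4}d^{-1/2}\qquad(x\notin P).
\]
The indices in $P$ are negligible by (a). \qed

\subsection{Proof of Auxiliary Lemmas}\label{aux}

\subsubsection{Proof of Lemma \ref{block}}
Apply Theorem \ref{flow} with $n=N$, $q=p$, $D=d$, $H=\Sigma+p(J-I)$, and $\cE$ the set of all pairs. Take $\cD=\{|w|\le10\sqrt d,\ \im w\ge c_1\sqrt d\}$. By Ward's identity, \eqref{hyp} holds with $\Lambda=1/(c_1\sqrt d)$ and $\sigma=\eps/2$.

The matrix $H+pI$ has rank at most $|P|+1$, so $\hat q\tr M(w)=-d/w+o(\sqrt d)$ on $\cD$. As long as $w(z)\in\cD$, we thus have $w+d/w=z+o(\sqrt d)$. The exact equation has one root in the lower half-plane, and its other root is $w_0=-\sqrt d/m_{\rm sc}(z/\sqrt d)$. So $w=w_0+o(\sqrt d)$. For small $c_1=c_1(\theta)$, the point $w_0$ is at distance at least $c\sqrt d$ from the complement of $\cD$. At $\eta=2\sqrt d$ the a priori bounds give $w\in\cD$, and by continuity $w$ stays in $\cD$ down to $\eta_1$.

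The first two claims now follow from Theorem \ref{flow}. For the lower bound, the assumptions on $u$ give $\|Hu\|\le2\sqrt d\|u\|$, and $\|M(w)u\|\ge\|u\|^2/\|(H-\bar w)u\|$. \qed

\subsubsection{Proof of Lemma \ref{lattice}}
Assume $\|B-pJ\|\le C\sqrt d$, and suppose that an admissible $v$ has $\Phi(v)<N^\eps$. Its mass on $Q$ is $o(\|v\|^2)$. So $\Phi(sv)\ge ps^2\|v\|^2/2$ for $s\le1/(2\|v\|_\infty)$. This range contains $s_1=N^\eps/(\sqrt p\|v\|)\le1$. Replace $v$ by $sv$, where $s$ is the first point after $s_1$ with $\Phi(sv)=N^\eps$. Then $\|v\|_\infty\ge1/2$. Choose a power of two $K$ with $K\sqrt N/2<\|v\|\le K\sqrt N$. We have
\[
N^{-\eps}\le K\le N^{C_2},\qquad\Phi(v)=N^\eps,\qquad\Phi(sv)\ge N^\eps\ \text{ for }s_K:=\frac{2N^\eps}{K\sqrt d}\le s\le1 .
\]

Round $v$ to a vector $y$, using $\mathbb Z$ off $Q$ and $N^{-1}\mathbb Z$ on $Q$. Then $\|v-y\|^2\le2N^\eps/p$ and $\|y\|\le2K\sqrt N$. There are at most $(CN^\eps K)^N$ such $y$. The triangle inequality for $\sqrt\Phi$ gives
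\begin{equation}\label{spread}
\Phi(sy)\ge N^\eps/4\qquad(s_K\le s\le1/2).
\end{equation}
Off $Q$, the vector $(B-E)y$ equals $(B-pJ-E)(y-v)+p\langle\one,y-v\rangle\one$. The first term has norm at most $CN^{(1+\eps)/2}$. So for any fixed $\alpha>0$ there are an integer $|\beta|\le N$ and a set $\mathcal X$ of at least $(1-\alpha)N$ indices such that
\begin{equation}\label{rows}
|((B-E)y)(x)-\beta|\le N^\eps\qquad(x\in\mathcal X).
\end{equation}

Now fix $K$, $\beta$, $\mathcal X$ and a vector $y$ satisfying \eqref{spread}. There is a set $I$ with $|I|\le\alpha N$ such that $p\sum_{j\in I}\dist(sy_j,\mathbb Z)^2\ge\alpha N^\eps/20$ for all $s\in[s_K,1/2]$. Indeed, a random set of density $\alpha/2$ works, by Chernoff's bound on a polynomially fine grid of $s$. Condition on all entries of $B$ except $B_{xj}$ with $x\in\mathcal X\setminus I$ and $j\in I$. The events \eqref{rows} with $x\notin I$ become independent. By Esseen's concentration inequality, each has probability at most
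\[
CN^\eps\int_{|s|\le N^{-\eps}}\exp\Big(-cp\sum_{j\in I}\dist(sy_j,\mathbb Z)^2\Big)ds\le\frac{CN^{2\eps}}{K\sqrt d}.
\]
For each of the $O(\log N)$ values of $K$, a union bound over $y,\beta,\mathcal X$ gives probability at most
\[
(CN^\eps K)^N\Big(\frac{CN^{2\eps}}{K\sqrt d}\Big)^{(1-2\alpha)N}\le\Big(\frac{CN^{3\eps}(K\sqrt d)^{2\alpha}}{\sqrt d}\Big)^N .
\]
This is below $e^{-N}$ when $\alpha$ is small in terms of $C_2$ and $\delta$. \qed

\section{Applications: Stochastic Block Models}

Let $A$ be the SBM of Section 1.1, assume \eqref{par}, and put $\mu_c=\max(\delta/2,\delta-\kappa)$. Fix $\eps,\theta>0$ and $E_0\in(-2,2)$. A \emph{bulk eigenvector} is a unit eigenvector with eigenvalue in $\cB_\theta$. Its \emph{mass} on a set is the sum of its squared entries there.

\begin{theorem}[Delocalized phases]\label{deloc}
Let $\mu>\mu_c$ and $L=\min(k,km/d)$.
\begin{enumerate}
\item[(a)] W.o.p., $\zeta\im\tr(A-z)^{-1}=\varrho(z)+o(1)$ for all $E\in\cB_\theta$ and $N^\eps\zeta\le\eta\le\sqrt d/2$.
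\item[(b)] W.o.p., every bulk eigenvector satisfies $\|u\|_\infty^2\le N^\eps/(NL)$, and has mass $1-o(1)$ on a union of at most $N^\eps L$ classes.
\item[(c)] $\Xi_{E_0\sqrt d}(A)$ converges in law to $\mathrm{Sine}_1$ with intensity $\rho_{\rm sc}(E_0)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Localized phase]\label{loc}
Let $\mu<\mu_c$. There is $c>0$ such that the following hold.
\begin{enumerate}
\item[(a)] With probability at least $1-N^{-c}$, in any orthonormal eigenbasis, all but $N^{-c}n$ of the bulk eigenvectors have mass at least $1-N^{-c}$ on one class.
\item[(b)] If $\kappa>0$, then $\Xi_{E_0\sqrt d}(A)$ converges in law to a Poisson process of intensity $\rho_{\rm sc}(E_0)$.
\item[(c)] W.o.p., every bulk eigenvector satisfies $\|u\|_\infty^2\le N^{\eps-1}$.
\end{enumerate}
\end{theorem}

Below $\sqrt d$ edges per class, localization does not depend on how the classes are joined.

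\begin{theorem}[Arbitrary connections]\label{arb}
Fix $\sigma>0$. Let $A=B_1\oplus\dots\oplus B_k+U$ with $k=N^{\kappa+o(1)}$, where the $B_a$ are independent adjacency matrices of $G(N,p)$. Let $U$ be the adjacency matrix of any deterministic set of edges between classes, with at most $N^{-\sigma}\sqrt d$ edges leaving each class. Then (a) and (b) of Theorem \ref{loc} hold.
\end{theorem}

\subsection{Arbitrary Connections between Classes}

We prove Theorem \ref{arb}, and may assume $\sigma\le1/2$. For a class $a$, let $A^{(a)}$ be $A$ with $V_a$ removed, and let $G^{(a)}$ be its resolvent. Let $P\subset V_a$ be the set of endpoints of the edges leaving $V_a$, and let $U_a$ be the block of $U$ from $V_a$ to its complement. The $V_a$ block of $G=(A-z)^{-1}$ is
\[
G_a=(B_a+\Sigma(z)-z)^{-1},\qquad\Sigma(z)=-U_a^TG^{(a)}(z)U_a .
\]
Here $\Sigma$ is independent of $B_a$, supported on $P\times P$, and has $\im\Sigma\le0$. So Theorem \ref{weg} applies to the expectation $\E_a$ over $B_a$. Put $s_x=\|G^{(a)}U_ae_x\|$ and $Z=\sum_{x\in P}s_x$.

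Fix $E\in\cB_\theta$ and $n^{-2}\le\eta\le\Delta$. Let $\mathcal S$ be the maximum of $\E\|Ge_x\|$ over all $x$ and all restrictions of $A$ to unions of classes. For $x\in V_a$, the part of $Ge_x$ outside $V_a$ is $-G^{(a)}U_aG_ae_x$. Thus
\[
\|Ge_x\|\le\|G_ae_x\|+\sum_{y\in P}|G_{yx}|s_y .
\]
Since $\E Z\le N^{-\sigma}\sqrt d\,\mathcal S$, Theorem \ref{weg}(a) gives $\mathcal S\le N^\eps\sqrt{N/d}+N^{\eps-\sigma}\mathcal S$. Hence $\mathcal S\le2N^\eps\sqrt{N/d}$, and
\begin{equation}\label{Z}
\PP(Z>Z_0)\le2N^{\eps-\sigma/2},\qquad Z_0:=N^{(1-\sigma)/2}.
\end{equation}

\subsubsection{Eigenvectors}
Take $\eta=n^{-2}$. Assign each bulk eigenvector to a point $E\in\cB_\theta\cap\eta\mathbb Z$ within $\eta$ of its eigenvalue. Call $(a,E)$ \emph{good} if $Z\le Z_0$ and $\dist(E,\spec A^{(a)})\ge3\eta$. This event does not depend on $B_a$. For each $a$, the expected number of bad $E$ is at most $7n+CN^{\eps-\sigma/2}\sqrt d/\eta$.

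Consider first the eigenvectors for which $(a,E)$ is bad for every $a$. By \eqref{mass}, their number is at most
\[
\sum_{(a,E)\text{ bad}}2\eta\im\tr G_a .
\]
By Theorem \ref{weg}(a), this has expectation at most $CN^{2\eps-\sigma/2}n$.

Suppose next that $(a,E)$ is good. Let $u$ be assigned to $E$, with eigenvalue $\lambda$, and let $u'$ be its part outside $V_a$. Then $u'=-G^{(a)}U_au|_{V_a}+(\lambda-z)G^{(a)}u'$, and $|\lambda-z|\,\|G^{(a)}\|\le1/2$. Therefore
\[
\|u'\|^2\le4\Big(\sum_{x\in P}s_x|u(x)|\Big)^2\le4Z\sum_{x\in P}s_xu(x)^2 .
\]
Sum this over all such $u$ and all good pairs. By \eqref{mass} and Theorem \ref{weg}(a), the expectation is at most $CkN^\eps Z_0^2=CN^{\eps-\sigma}n$. Markov's inequality now gives (a).

\subsubsection{Eigenvalues}
Let $\kappa>0$, $E=E_0\sqrt d$ and $\rho=\rho_{\rm sc}(E_0)$. Let $g(x)=\sum_jt_j\im(x-\omega_j)^{-1}$ be a finite sum with $t_j\ge0$ and $\omega_j\in\mathbb H$. Put $z_j=E+\zeta\omega_j$ and
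\[
g[X]=\int g\,d\Xi_E(X)=\sum_jt_j\zeta\im\tr(X-z_j)^{-1}.
\]
As in \cite{Min}, it suffices to prove $\E e^{-g[A]}\to\exp(-\rho\int(1-e^{-g}))$.

Let $Y=B+\Sigma$, with $\Sigma$ as in Theorem \ref{weg}(b). That result shows that the finite measure $k\,\E\,\Xi_E(Y)(dx)/(1+x^2)$ converges weakly to $\rho\,dx/(1+x^2)$. By Theorem \ref{weg}(c), configurations with two or more points in a bounded interval contribute $o(1/k)$ to the expected count there. Truncating $g$ to a large interval, we obtain, uniformly in $\Sigma$ and $0\le s\le1$,
\begin{equation}\label{onept}
k\,\E\big[g[Y]e^{-sg[Y]}\big]\to\rho\int ge^{-sg}.
\end{equation}

Define $s_x$ and $Z$ at $z_0=E+i\zeta$. Let $\Sigma_0=\re\Sigma(z_0)$, $Y_a=B_a+\Sigma_0$ and $\hat G=(Y_a-z)^{-1}$. By \eqref{res},
\[
|\Sigma'(z_j)_{xy}|\le Cs_xs_y,\qquad|(\Sigma(z_j)-\Sigma_0)_{xy}|\le C\zeta s_xs_y .
\]
We have the identities
\[
\tr G-\tr G^{(a)}=\tr G_a-\tr(\Sigma'G_a),\qquad\tr\hat G-\tr G_a=\tr\big(\hat G(\Sigma-\Sigma_0)G_a\big).
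\]
At $z_j$ we also have $\zeta\|\hat Ge_x\|^2\le C\im\hat G_{xx}$, and likewise for $G_a$. So by Theorem \ref{weg}(a), the last trace in each identity has $\E_a$-expected modulus at most $CZ^2N^\eps/\sqrt d$. Put $F_a=\sum_jt_j\zeta\im\tr G_a(z_j)$. On $\{Z\le Z_0\}$ this gives
\[
\E_a\big|F_a-g[Y_a]\big|+\E_a\big|g[A]-g[A^{(a)}]-g[Y_a]\big|\le CN^{\eps-\sigma}/k .
\]
By Lemma \ref{block}, $g[Y_a]\le CN^\eps$ w.o.p. By \eqref{Z} and Theorem \ref{weg}(a), $\E[F_a;Z>Z_0]=o(1/k)$. Combining these facts with \eqref{onept},
\[
k\,\E\big[F_ae^{-sg[A]}\big]=\E e^{-sg[A^{(a)}]}\cdot\rho\int ge^{-sg}+o(1).
\]
The same estimates show that $g[A]-g[A^{(a)}]\to0$ in probability. Since $\sum_aF_a=g[A]$, the function $\ell(s)=\E e^{-sg[A]}$ satisfies $\ell'=-\ell\,\rho\int ge^{-sg}+o(1)$. Integrating over $[0,1]$ proves (b). \qed

\subsection{The Phase Diagram}

Generate the SBM in two rounds. First take $A^0=\bigoplus_aB_a$, with independent $B_a\sim G(N,p')$ and $p'=(p-q)/(1-q)=(1+o(1))p$. Then add each non-edge of $A^0$ with probability $q$. Given $A^0$, we have $A=X_T$, where $\cE$ is the set of non-edges and
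\[
H=H_0+qJ,\qquad H_0=(1-q)A^0-qI .
\]
Let $M^0=(H_0-w)^{-1}$, with diagonal blocks $M^0_a$. After an affine change of $w$, Lemma \ref{block} and Theorem \ref{weg} apply to each $M^0_a$. Given $\gamma$ with
\begin{equation}\label{gam}
\max\big(N^{-2\eps}\Gamma,\ N^{-1+3\eps},\ N^{2\eps}\sqrt q\big)\le\gamma\le N^{-3\eps}\sqrt d,
\end{equation}
put $\cD=\{\re w\in\cB_{\theta/2},\ \gamma\le\im w\le\sqrt d\}$ and $\Lambda=C(d^{-1/2}+N^{\eps-1}/\gamma)$. The identities
\begin{equation}\label{ids}
N\Gamma=m/\sqrt d,\qquad\Gamma/\zeta=\Gamma^2/q=q/\zeta^2=km/d
\end{equation}
show that $\gamma=N^{-2\eps}\Gamma$ satisfies \eqref{gam} when $\mu>\mu_c$ and $\eps$ is small. This is where both thresholds enter.

\begin{lemma}\label{sub}
Let $G$ be the resolvent of $X_t$, where $t=(1-o(1))T$. W.o.p., for $E\in\cB_\theta$ and $2\gamma\le\eta\le\sqrt d/2$, we have $w=w(z)\in\cD$ and
\begin{equation}\label{subeq}
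\begin{gathered}
\im G_{xx}(z)=(1+o(1))\im M^0_{xx}(w),\qquad|G_{xy}(z)|^2\le C\Lambda\im G_{xx}(z),\\
|w-z|\le CN^{2\eps}(\Gamma+q/\gamma).
\end{gathered}
\end{equation}
If $\mu>\mu_c$ and $\gamma=N^{-2\eps}\Gamma$, the same holds for all $N^{3\eps}\zeta\le\eta\le\sqrt d/2$. In that case $\im w\asymp\eta+\Gamma$, and
\begin{equation}\label{dos}
\zeta\im\tr M^0(w')=\varrho(w')+o(1)\qquad\text{for all }w'\in\cD .
\end{equation}
\end{lemma}

\begin{proof}
We first check \eqref{hyp} for $M^0$. If $\im w\ge\eta_1$, it follows from Lemma \ref{block}. Otherwise let $w_1=\re w+i\eta_1$. Then $\|M^0(w)e_x\|^2\ge\|M^0(w_1)e_x\|^2\asymp1/(\sqrt d\,\eta_1)$. By \eqref{res},
\[
|M^0_{xy}(w)|^2\le C\eta_1d^{-1/2}\|M^0(w)e_x\|^2\le\Lambda\im M^0_{xx}(w).
\]

Next we show that the term $qJ$ is negligible. W.o.p. $(H_0-w)\one=d'\one+r$, with $d'=N(p-q)$ and $\|r\|\le C\sqrt{nd}$. So $M^0\one=(\one-M^0r)/d'$. Using this identity once and twice, respectively, gives
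\[
|(M^0\one)_x|\le C\sqrt{n/d}\,\|M^0e_x\|,\qquad q|\one^TM^0\one|\le C\frac{qn}d\Big(1+\frac1\gamma\Big)=o(1).
\]
Since $qn/(d\gamma)\le N^{2\eps}d^{-1/2}$, the rank one perturbation formula gives
\[
|M_{xy}-M^0_{xy}|\le CN^{2\eps}d^{-1/2}\sqrt{\im M^0_{xx}\im M^0_{yy}} .
\]
By \eqref{gam}, $\Lambda\le N^{-\eps}$ and $d\Lambda q/\gamma\le CN^{2\eps}p$. So, conditionally on $A^0$, Theorem \ref{flow} applies with $D=2d$, $\sigma=\eps$ and $\cV$ the standard basis.

The traces $\tr M^0_a(w)$ are independent. Each is at most $N\Lambda$ in modulus w.o.p., and has expected modulus at most $N^\eps/\Delta$. Bernstein's inequality and a net in $w$ give $|\tr M^0|\le N^{2\eps}(1/\zeta+1/\gamma)$ on $\cD$, w.o.p. Hence \eqref{subeq} holds whenever $w(z)\in\cD$ and $\eta\ge N^\eps q/\gamma$.

Now decrease $\eta$ from $\sqrt d/2$, where the a priori bounds give $w\in\cD$. Since \eqref{subeq} gives $|w-z|=o(\sqrt d)$, the point $w$ can leave $\cD$ only through the line $\im w=\gamma$. This is impossible while $\eta\ge2\gamma$, which proves the first claim.

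Let $\mu>\mu_c$ and $\gamma=N^{-2\eps}\Gamma$. If $\mu>\delta$, then \eqref{dos} follows from Lemma \ref{block}. Otherwise $\kappa>0$, and w.o.p. each term $\zeta\im\tr M_a^0$ is at most
\[
\zeta N\Lambda\le CN^{3\eps}(1+d/m)/k\le N^{-\eps}.
\]
Then \eqref{dos} follows from Theorem \ref{weg}(b) and Bernstein's inequality. By Theorem \ref{flow} and \eqref{dos},
\[
\im w-\eta=(1+o(1))\,q\im\tr M^0(w)\asymp\Gamma .
\]
So $w$ never reaches $\im w=\gamma$, down to $\eta=N^\eps q/\gamma=N^{3\eps}\zeta$.
\end{proof}

\subsubsection{Proof of Theorem \ref{deloc}}
Take $\gamma=N^{-2\eps}\Gamma$, so that $\Lambda\le CN^{3\eps}(d^{-1/2}+\sqrt d/m)$. We prove the theorem with a multiple of $\eps$ in place of $\eps$. Part (a) follows from \eqref{subeq} and \eqref{dos}. Since
\[
\Lambda(1+d\zeta)\le CN^{3\eps}\Big(\frac1{\sqrt d}+\frac{\sqrt d}m+\frac pk+\frac{pd}{km}\Big)
\]
is polynomially small, Lemma \ref{sub} also verifies the hypotheses of Theorem \ref{univ}, conditionally on $A^0$. This proves (c).

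For (b), let $u$ have eigenvalue $\lambda\in\cB_\theta$. Take $\eta=N^{3\eps}\zeta$ and $w=w(\lambda+i\eta)$. By \eqref{mass} and \eqref{subeq},
\[
u(x)^2\le4\eta\im M^0_{xx}(w)\le CN^{6\eps}(1+d/m)/n\le CN^{6\eps}/(NL).
\]
The statement on the support is trivial if $\mu>\delta$, so let $\mu\le\delta$. Put $K=N^{4\eps}$ and $w'=\re w+iK\im w$, and recall that $\im w\asymp\Gamma$. Call a class \emph{resonant} if its block of $H_0$ has an eigenvalue within $K\im w$ of $\re w$. By \eqref{dos} at $w'$, there are at most $CK\Gamma/\zeta=CKkm/d$ resonant classes. Every other class satisfies
\begin{equation}\label{nonres}
\im\tr M_a^0(w)\le\frac2K\im\tr M_a^0(w').
\end{equation}
So the mass of $u$ on those classes is at most $C\eta/(K\zeta)=CN^{-\eps}$. \qed

\subsubsection{Proof of Theorem \ref{loc}}
Since $\mu<\delta$, the choice $\gamma=\eta_1$ satisfies \eqref{gam}. Then \eqref{mass} and \eqref{subeq} at $\eta=2\eta_1$ give (c).

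If $\mu<\delta/2$, condition on the edges between classes. W.o.p. at most $2m$ of them leave each class, and Theorem \ref{arb} gives (a) and (b).

It remains to treat $\delta/2\le\mu<\delta-\kappa$. Here $\kappa<\delta/2$ and $km\ll d$. By \eqref{ids}, the choice $\gamma=N^{-2\eps}\zeta/2$ satisfies \eqref{gam}, and \eqref{subeq} gives $|w-z|=o(\gamma)$. So w.o.p.
\begin{equation}\label{same}
\im G_{xx}(z)=(1+o(1))\im M^0_{xx}(z)\qquad(E\in\cB_\theta,\ 2\gamma\le\eta\le\sqrt d/2).
\end{equation}
In particular $g[A]=(1+o(1))g[H_0]$. The blocks of $H_0$ are independent. Integrating \eqref{onept} over $s\in[0,1]$ therefore gives $\E e^{-g[H_0]}\to\exp(-\rho\int(1-e^{-g}))$ when $\kappa>0$. This proves (b).

For (a), take $\eta=2\gamma$ and $K=N^\eps$. Assign each bulk eigenvector to a point $E\in\cB_\theta\cap\eta\mathbb Z$ within $\eta$ of its eigenvalue. Say that class $a$ \emph{owns} $E$ if it is the only class whose block of $H_0$ has an eigenvalue within $K\eta$ of $E$. By Theorem \ref{weg}(b), a given block has such an eigenvalue with probability at most $CN^{-\eps}/k$.

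If $a$ does not own $E$, then either its block has no such eigenvalue, or some other block has one. In the first case we use the inequality \eqref{nonres} at $z$, and in the second we use independence. With Theorem \ref{weg}(b), this gives
\[
\E\big[\im\tr M_a^0(z);\ a\text{ does not own }E\big]\le CN^{-\eps}/\Delta .
\]
Sum over $a$ and $E$, using \eqref{mass} and \eqref{same}. The total mass that bulk eigenvectors place outside the owner of their point has expectation at most $CN^{-\eps}k\sqrt d/\Delta=CN^{-\eps}n$. Markov's inequality gives (a) with $c=\eps/4$. \qed

\end{document}
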